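# Leray's flux problem in plane exterior domains, and Hamel's non-uniqueness for arbitrary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary Navier–Stokes equations in a plane exterior domain have a solution with finite Dirichlet integral for every boundary datum, with no condition on the fluxes. If the total flux is less than $-4\pi$, we prove that there is a continuum of solutions that vanish at infinity. No smallness or symmetry is assumed, and the obstacles have arbitrary shape.

## 1. Introduction

Let $\Omega=\mathbb R^2\setminus\bigcup_{j=1}^N\overline{O_j}$, $N\ge1$, where the $O_j$ are bounded simply connected Lipschitz domains with disjoint closures. Put $\Gamma_j=\partial O_j$. Throughout, $a\in H^{1/2}(\partial\Omega)$, and $f\in L^2(\Omega)$ has bounded support. We study
$$-\Delta u+u\cdot\nabla u+\nabla p=f,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=a\ \text{ on }\partial\Omega. \tag{1}$$
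A *D-solution* is a distributional solution with $u\in H^1_{\rm loc}(\overline\Omega)$, $p\in L^2_{\rm loc}(\overline\Omega)$ and $\nabla u\in L^2(\Omega)$. With $n$ the outer normal of $\Omega$, the fluxes into the fluid are
$$\Phi_j=-\int_{\Gamma_j}a\cdot n,\qquad \Phi=\sum_{j=1}^N\Phi_j=2\pi\nu .$$

### Known results

D-solutions were known to exist for large data under each of the following hypotheses (with varying regularity assumptions):

- all $\Phi_j=0$ (Leray [15]);
- $\sum|\Phi_j|<2\pi$ (A. Russo [19]);
- reflection symmetry (Korobkov–Pileckas–Russo [10]);
- $\Phi=0$ (Korobkov–Pileckas–Russo [13]).

The last result builds on their solution of Leray's problem in bounded domains [11], which Zhang [20] recently extended to Lipschitz boundaries. In a bounded domain, zero total flux is necessary. In an exterior domain it is not, and existence for arbitrary fluxes is stated as open in [13] and in the introductions of [16, 17].

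Much less was known about solutions with $u\to0$ at infinity. They exist under symmetry about two axes [18]. Without symmetry, they exist outside a *disk* for *small* perturbations of suitable flows $(\nu x+\mu x^\perp)/|x|^2$ (Hillairet–Wittwer [9], Higaki [8], Guo–Hillairet [7], Li–Pan [16]). For $\nu<-2$ these solutions are not unique [7, 16], which extends a classical example of Hamel [3, §XII.2]. In the whole plane, with no obstacle, large forces of integral zero are treated in [6].

### New results

**Theorem A.** *For all $\Omega,a,f$ as above, problem (1) has a D-solution. If the data are invariant under a nontrivial finite group of rotations, there is a D-solution that tends to zero uniformly at infinity.*

**Theorem B.** *Let $\Phi<-4\pi$. There is $L_0=L_0(\Omega,a,f)$ such that, for every $L>L_0$, problem (1) has a D-solution with*
$$\|\operatorname{curl}u\|_{L^2(\Omega)}=L,\qquad \operatorname{curl}u\in L^1(\Omega),$$
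*and, for some $\mu_\infty\in\mathbb R$,*
$$u(x)=\frac{\nu x+\mu_\infty x^\perp}{|x|^2}+o\Big(\frac1{|x|}\Big)\qquad\text{uniformly as }|x|\to\infty. \tag{2}$$
*In particular, (1) has a continuum of solutions that vanish at infinity.*

Theorem A removes every flux condition. Theorem B solves the full problem with the fluid at rest at infinity, under one inequality on the total flux. For nonsymmetric data with $\Phi\ge-4\pi$ we do not identify the limit at infinity, and we do not treat a prescribed nonzero limit.

### The idea

We start from the mechanism used by Li and Pan [17, §§2.1, 4.2] for small axisymmetric flows outside a periodic cylinder; see also [7]. They keep the flux carrier $\nu x/|x|^2$ in the principal part of the equations. The zero mode of the swirl then has the homogeneous solutions $r^{-1}$ and $r^{1+\nu}$. For $\nu<-2$, the circulation at infinity is therefore a free parameter.

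We use this mechanism non-perturbatively. On a large circle we prescribe the swirl $\mu/R$ and a constant Bernoulli head, and we leave the normal velocity free. The zero-mode equation becomes an exact nonlinear identity (Lemma 3). When $\nu<-2$, this identity and the maximum principle bound $\mu$ independently of $R$. Theorem A comes from $\mu=0$, and Theorem B from continuation in $\mu$.

We borrow several other ideas. Boundary conditions on the head go back to [2]. The estimate of the mean pressure is due to Gilbarg and Weinberger [5]. Lemma 4 is a form of an observation in [14], based on Amick [1]. Section 4 recasts the level-set argument of [11] as a capacity estimate, on Lipschitz collars as in [20]. All of these steps are proved below.

## 2. The truncated problem

Write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, $S_r=\partial B_r$ and $\Omega_r=\Omega\cap B_r$. Polar components are $u_r,u_\theta$, and a bar denotes the mean over $S_r$. Scaling preserves the fluxes, so we may assume that the obstacles and the support of $f$ are compactly contained in $B_1$.

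Fix a divergence-free $A\in H^1_{\rm loc}(\overline\Omega)$ with trace $a$ and with $A=\nu x/|x|^2$ for $|x|\ge1$. It exists because these boundary values have zero total flux through $\partial\Omega_1$. Then $A\in L^4$, $\nabla A\in L^2$, and $\operatorname{curl}A$ has bounded support. Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $0$ on $B_{4/3}$ and to $1$ outside $B_{5/3}$. Put $Z=\chi x^\perp/|x|^2$.

Let $\omega=\operatorname{curl}u$, and let $P=p+|u|^2/2$ be the head. For $R\ge4$, $\lambda\in[0,1]$ and $\mu\in\mathbb R$, *problem $(R,\lambda,\mu)$* is
$$\nabla P=\nabla^\perp\omega-\omega u^\perp+\lambda f,\qquad \operatorname{div}u=0\quad\text{in }\Omega_R, \tag{3}$$
$$u=\lambda a\ \text{ on }\partial\Omega,\qquad u_\theta=\mu/R,\quad P=0\ \text{ on }S_R .$$
Equation (3) is the Navier–Stokes system with force $\lambda f$. For $|x|>1$ it implies
$$\Delta\omega=u\cdot\nabla\omega,\qquad \operatorname{div}(\nabla P-Pu)=\omega^2. \tag{4}$$
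Stokes' formula gives
$$\int_{\Omega_R}\omega=2\pi\mu+\lambda\int_{\partial\Omega}a\cdot n^\perp. \tag{5}$$
Unmarked norms and integrals are over $\Omega_R$. **Constants never depend on $R$, $\lambda$ or $\mu$.**

If $y\in H^1(B_R)$ is divergence-free and $y_\theta$ is constant on $S_R$, then
$$\int_{B_R}|\nabla y|^2+\frac1R\int_{S_R}|y|^2=\int_{B_R}(\operatorname{curl}y)^2,\qquad \|y\|_{L^4(B_R)}\le C\|\operatorname{curl}y\|_{L^{4/3}(B_R)}. \tag{6}$$
For the identity, note that $(\operatorname{div}y)^2+(\operatorname{curl}y)^2=|\nabla y|^2+2\det\nabla y$. For smooth fields with $y_\theta$ constant on $S_R$,
$$2\int_{B_R}\det\nabla y=\int_0^{2\pi}y^\perp\cdot\partial_\theta y\,d\theta=\int_0^{2\pi}|y|^2d\theta ,$$
and the general case follows by density. For the inequality, write $y=\nabla^\perp\psi$. Then $\Delta\psi=\operatorname{curl}y$, and $\partial_r\psi$ equals the constant $(2\pi R)^{-1}\int_{B_R}\operatorname{curl}y$ on $S_R$. The $W^{2,4/3}$ Neumann estimate and Sobolev's embedding give the inequality for $R=1$, and it is scale invariant.

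Let
$$X_R=\{\varphi\in H^1(\Omega_R):\varphi|_{\partial\Omega}=0,\ \varphi_\theta|_{S_R}=0\},$$
and let $W_R$ be its divergence-free subspace. By (6), $\|\operatorname{curl}\varphi\|_2$ is an equivalent Hilbert norm on $W_R$. A *solution* of problem $(R,\lambda,\mu)$ is a field $u=\lambda A+\mu Z+w$, with $w\in W_R$, such that
$$\ell(\varphi):=\int\big(\omega\operatorname{curl}\varphi+\omega u^\perp\cdot\varphi-\lambda f\cdot\varphi\big)=0\qquad\text{for all }\varphi\in W_R .$$
The map $\operatorname{div}:X_R\to L^2(\Omega_R)$ is onto, by Bogovskii's theorem and because $\chi x\in X_R$ has nonzero flux. So there is a unique $P\in L^2(\Omega_R)$ with $\ell(\varphi)=\int P\operatorname{div}\varphi$ on $X_R$. We always write $J=\|\omega\|_2$.

**Lemma 1.** *A solution satisfies (3), with $u\in H^2_{\rm loc}(\Omega_R)$ and $P\in H^1_{\rm loc}(\Omega_R)$. It is smooth on $\{1<|x|\le R\}$, and $P=0$ on $S_R$. For every $\varphi\in H^1(\Omega_R)$ vanishing on $\partial\Omega$,*
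$$\ell(\varphi)-\int P\operatorname{div}\varphi=\int_{S_R}\omega\varphi_\theta. \tag{7}$$

*Proof.* Interior regularity is classical [3]. To reach $S_R$, test with $\nabla(\chi\phi)$, where $\phi\in C^\infty(\overline{B_R})$ vanishes on $S_R$. This shows that $\chi P$ is the very weak solution in $B_R$, with zero Dirichlet data, of
$$\Delta(\chi P)=-\operatorname{div}(\chi\omega u^\perp)+(\text{a smooth function}).$$
Very weak solutions are unique, so the usual regularity theory applies to $\chi P$.

Suppose $\omega u\in W^{l,4/3}$ near $S_R$, as is true for $l=0$. Then $P\in W^{l+1,4/3}$ there, with zero trace, and $\omega\in W^{l+1,4/3}$ by (3). The Neumann problem for the stream function of $u-\lambda A$ gives $u\in W^{l+2,4/3}$. Hence $\omega u\in W^{l+1,4/3}$, and smoothness follows by induction. Integration by parts near $S_R$ gives (7). ∎

**Lemma 2.** *Every solution satisfies the following estimates.*

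(a) *$\|\nabla u\|_2\le C(1+J)$, and $\|u\|_{H^1(\Omega_r)}^2+\|P\|_{L^2(\Omega_r)}\le C_r(1+J)^2$ for $2\le r\le R$.*

(b) *$\|u\|_4\le C(1+J^{1/2}\|\omega\|_1^{1/2})$.*

(c) *On $E=\{2<|x|<R\}$, $\ \|\nabla P\|_{L^{4/3}(E)}+\|P\|_{L^4(E)}\le CJ(1+\|u\|_4)$.*

*Proof.* Apply (6) to $y=u-\lambda A$, extended by zero into the obstacles. With Poincaré's and Hölder's inequalities, this gives the velocity bounds in (a) and (b). It also gives
$$|\bar p(R)|=\tfrac12\overline{|u|^2}(R)\le C(1+J)^2 .$$
For $r>1$, the radial momentum equation reads $r\partial_rp=u^\perp\cdot\partial_\theta u-\partial_\theta\omega$. By Wirtinger's inequality,
$$|\bar p'(r)|=r^{-1}\Big|\overline{(u-\bar u)^\perp\cdot\partial_\theta u}\Big|\le r\,\overline{|\nabla u|^2}.$$
So $|\bar p|\le C(1+J)^2$ on $(1,R)$. The mean $c$ of $P$ over $D=\{1<|x|<2\}$ therefore obeys the same bound. By (3), $\|\nabla P\|_{H^{-1}(\Omega_r)}\le C_r(1+J)^2$. Nečas' inequality now proves (a).

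For (c), put $\tilde P=c+\chi(P-c)$ on $B_R$. By (3),
$$\nabla\tilde P-\nabla^\perp(\chi\omega)=F:=-\chi\omega u^\perp+(P-c)\nabla\chi-\omega\nabla^\perp\chi .$$
Nečas' inequality on $D$ gives $\|P-c\|_{L^2(D)}\le C(J+\|\omega u\|_{4/3})$. Hence $\|F\|_{4/3}\le CJ(1+\|u\|_4)$. Now $\Delta\tilde P=\operatorname{div}F$ in $B_R$, and $\tilde P=0$ on $S_R$. The estimates $\|\tilde P\|_4\le C\|\nabla\tilde P\|_{4/3}\le C\|F\|_{4/3}$ on $B_R$ are scale invariant, and (c) follows. ∎

The next lemma is the nonlinear form of the zero-mode equation.

**Lemma 3.** *For every solution there is a number $M$, with $|M|\le C(1+J)^2$, such that*
$$T:=\int_{S_R}\omega u_\theta=\int_{S_R}\partial_rP=\frac{2\pi}{R^2}\big(M\mu+(\lambda\nu+2)\mu^2\big). \tag{8}$$

*Proof.* The two integrals agree because $\partial_rP=\omega u_\theta-r^{-1}\partial_\theta\omega$. For $r>1$, the mean of the angular component of (3), together with $\operatorname{div}u=0$, gives
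$$\bar\omega'=\overline{\omega u_r}=r^{-2}\big(r^2\,\overline{u_ru_\theta}\big)'.$$
Since $r\bar\omega=(r\overline{u_\theta})'$, the quantity
$$M=r^2\bar\omega-2r\,\overline{u_\theta}-r^2\,\overline{u_ru_\theta}$$
is constant on $(1,R]$. Averaging over $1<r<2$ and using Lemma 2(a) bounds $M$. On $S_R$ we have $u_\theta=\mu/R$ and $\overline{u_r}=\lambda\nu/R$. Thus $R^2\bar\omega(R)=M+(\lambda\nu+2)\mu$. Finally, $T=2\pi\mu\,\bar\omega(R)$. ∎

## 3. Closed level curves of the head

Fix a solution. Call $t\neq0$ a *separating level* if it is a regular value of $P$ on $\{1<|x|<R\}$, and $P/t>1$ on $S_\rho$ for some $\rho\in(2,3)$.

Given such a level, let $U$ be the connected component of $\{\rho<|x|<R,\ P/t<1\}$ that adjoins $S_R$. Then $\partial U=S_R\cup\Sigma$, where $\Sigma$ is a nonempty finite union of smooth closed curves on which $P=t$. Put $V=B_R\setminus U$, so that $|V|\ge4\pi$. We extend $\omega$ by zero into the obstacles.

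For a regular value $s\notin\{0,t\}$, the set $\Sigma_s=U\cap\{P=s\}$ is compact, so it is a finite union of smooth closed curves. Orient them by $\tau=\nabla^\perp P/|\nabla P|$. Rotating (3) gives $\omega u=\nabla\omega+\nabla^\perp P$. Therefore
$$\omega\,u\cdot\tau=\partial_\tau\omega+|\nabla P|\qquad\text{on }\Sigma_s. \tag{9}$$

**Lemma 4.** *The vorticity has no zero in $U$.*

*Proof.* By (9), $\partial_\tau\omega<0$ at every zero of $\omega$ on $\Sigma_s$. A periodic $C^1$ function whose derivative is negative at each of its zeros has no zeros. By Sard's theorem, $P(U\cap\{\omega=0\})$ therefore has measure zero.

Since $P$ is not constant on $U$, (3) shows that $\omega\not\equiv0$ there. Suppose $\omega$ has a zero in $U$. Then there is an open disk, compactly contained in $U$, with no zero inside and with a zero $x_0$ on its boundary. By (4) and Hopf's lemma, $\nabla\omega(x_0)\ne0$. Near $x_0$, the set $\{\omega=0\}$ is thus a smooth arc with tangent $\nabla^\perp\omega$. On this arc $\nabla P=\nabla^\perp\omega$, so $P$ is strictly monotone along it. Then $P(U\cap\{\omega=0\})$ contains an interval, a contradiction. ∎

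**Lemma 5.** *If $t<0$ is a separating level, then*
$$T\ge0,\qquad |V|\le\frac{\pi\mu^2}{2|t|},\qquad \|\omega\|_1\le2\pi|\mu|+J|V|^{1/2}.$$
*In particular, $\mu\neq0$.*

*Proof.* By (4) and the maximum principle, $P\le0$ for $\rho\le|x|\le R$. So $\partial_rP\ge0$ on $S_R$, and $T\ge0$.

Let $\sigma=\pm1$ be the sign of $\omega$ on $U$. For $t<s<0$, put $U_s=U\cap\{P>s\}$ and
$$\gamma(s)=2\pi\sigma\mu-\int_{U_s}|\omega| .$$
This function is nondecreasing and at most $2\pi|\mu|$. For regular $s$, Stokes' formula gives $\gamma(s)=\sigma\int_{\Sigma_s}u\cdot\tau$. Divide (9) by $\omega$ and integrate; the term $\partial_\tau\log|\omega|$ contributes zero. Using also the coarea formula, we get
$$\gamma(s)=\int_{\Sigma_s}\frac{|\nabla P|}{|\omega|}>0,\qquad \gamma'(s)=\int_{\Sigma_s}\frac{|\omega|}{|\nabla P|}.$$
Letting $s\downarrow t$ in $\gamma(s)>0$ gives $\int_U|\omega|\le2\pi|\mu|$. Together with $\int_V|\omega|\le J|V|^{1/2}$, this bounds $\|\omega\|_1$.

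The curves $\Sigma_s$ bound the set $B_R\setminus U_s\supset V$. By the Cauchy–Schwarz and isoperimetric inequalities,
$$\gamma(s)\gamma'(s)\ge(\operatorname{length}\Sigma_s)^2\ge4\pi|V| .$$
Since $\gamma^2$ is nondecreasing, integration over $(t,0)$ yields $(2\pi\mu)^2\ge8\pi|t||V|$. ∎

**Lemma 6.** *If $\mu=0$, $J\ge1$, and $t>0$ is a separating level, then $\lambda\Phi t\le J^2$ and*
$$t\le CJ^{3/2}\big(1+(J^2-\lambda\Phi t)^{1/4}\big).$$

*Proof.* Integrate the second equation of (4) over $U$. The circle $S_R$ contributes $T=0$. On $\Sigma$, with $n$ the outer normal of $U$, we have $\partial_nP\ge0$ and $\int_\Sigma u\cdot n=-\lambda\Phi$. Hence $\int_U\omega^2\ge\lambda\Phi t$, that is,
$$e:=\int_V\omega^2\le J^2-\lambda\Phi t .$$
By Lemma 4 and (5), $\int_U|\omega|=|\int_U\omega|\le C+\int_V|\omega|$. So $\|\omega\|_1\le C+2(e|V|)^{1/2}$, and Lemma 2(b) gives
$$\|u\|_4\le CJ^{1/2}\big(1+(e|V|)^{1/4}\big).$$
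The function equal to $P$ on $U$ and to $t$ on $V$ belongs to $W^{1,4/3}_0(B_R)$. By Sobolev's inequality and Lemma 2(c),
$$t|V|^{1/4}\le C\|\nabla P\|_{L^{4/3}(U)}\le CJ^{3/2}\big(1+(e|V|)^{1/4}\big).$$
Divide by $|V|^{1/4}\ge1$. ∎

## 4. Large solutions have separating levels

**Proposition 7.** *Let $(u_k,P_k)$ solve problems $(R_k,\lambda_k,\mu_k)$, with $J_k\to\infty$ and $T_k\le1$. Along a subsequence, $\lambda_k\to\lambda$ and one of the following holds.*

(i) *For all large $k$, $P_k<-1$ on some circle $S_{\rho_k}$ with $2<\rho_k<3$.*

(ii) *There is $m>0$ with $\lambda\Phi m\ge1$ such that, for each $t<m$ and all large $k$, $P_k>tJ_k^2$ on some circle $S_{\rho_k}$ with $2<\rho_k<3$.*

*Proof.* **Step 1: the Euler limit.** Put $v_k=u_k/J_k$, $\xi_k=\omega_k/J_k$ and $Q_k=P_k/J_k^2$. By Lemma 2(a), we may assume that $\lambda_k\to\lambda$, that $v_k\to v$ weakly in $H^1(\Omega_4)$ and strongly in $L^4(\Omega_4)$, and that $Q_k\rightharpoonup Q$ in $L^2(\Omega_4)$. Then $v=0$ on $\partial\Omega$. With $\xi=\operatorname{curl}v$, equation (3) gives
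$$\nabla Q=-\xi v^\perp. \tag{10}$$
In particular, $Q\in W^{1,4/3}(\Omega_4)$. Moreover,
$$\Delta Q_k=\operatorname{div}(\lambda_kJ_k^{-2}f-\xi_kv_k^\perp).$$
By interior estimates, $Q_k$ is bounded in $W^{1,4/3}_{\rm loc}(\Omega_4)$. So $Q_k\to Q$ strongly in $L^{4/3}_{\rm loc}(\Omega_4)$.

**Step 2: curves around the obstacles.** The $\Gamma_j$ have disjoint one-sided neighbourhoods in $\Omega_1$ with bi-Lipschitz coordinates $(\vartheta,h)\in\mathbb T\times[0,1)$, where $h=0$ on $\Gamma_j$. These are obtained by flowing along a smooth transversal field. Let $\Gamma_j^h$ be the curve at height $h$.

By Hardy's inequality, $v/h\in L^2$ on such a neighbourhood. Hence, by (10),
$$\int_0^1\operatorname*{osc}_{\Gamma_j^h}Q\ \frac{dh}h\le C\iint|\xi|\,\frac{|v|}h\,d\vartheta\,dh<\infty .$$
So the oscillation is arbitrarily small on sets of arbitrarily small heights that have positive measure. Also, $Q(\cdot,h)$ tends to the trace of $Q$ in $L^1(\mathbb T)$ as $h\to0$. Therefore this trace is a constant $q_j$. Moreover, for each $\eta>0$, we have $\sup_{\Gamma_j^h}|Q-q_j|<\eta$ on a set of heights of positive measure.

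On $\mathbb T$ one has $\|\phi\|_\infty\le C\|\phi\|_{L^{4/3}}^{1/4}\|\phi\|_{W^{1,4/3}}^{3/4}$. With Step 1 and Hölder's inequality, this shows that $h\mapsto\sup_{\Gamma_j^h}|Q_k-Q|$ tends to zero in $L^{4/3}_{\rm loc}(0,1)$. Pass to a subsequence along which it tends to zero for almost every $h$. Then, for each $\eta>0$, there are heights $h_j>0$ such that
$$|Q_k-q_j|<\eta\ \text{ on }\Gamma_j^{h_j}\qquad\text{for all }j\text{ and all large }k. \tag{11}$$

**Step 3: a weighted energy inequality.** Put $q_0=0$ and $\Phi_0=-\Phi$. Let $G\ge0$ be smooth and nondecreasing, with $G'$ compactly supported in $\mathbb R\setminus\{q_0,\dots,q_N\}$. Let $H'=G$. Choose $\eta$ smaller than the distance from $\operatorname{supp}G'$ to the $q_j$, and choose $h_j$ as in (11).

For a smooth $\beta$ with $\operatorname{supp}\beta'\subset\operatorname{supp}G'$, define $[\beta]_k$ to be $\beta(q_j)$ between $\Gamma_j$ and $\Gamma_j^{h_j}$, and $\beta(Q_k)$ elsewhere in $\Omega_{R_k}$. By (11) and Lemma 1, for large $k$ this function lies in $H^1\cap L^\infty$ and is constant near each boundary component.

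Put $g=[G]_k$ and $I_k=\int\nabla g\cdot\nabla Q_k\ge0$. We claim that
$$\limsup_{k\to\infty}\Big(I_k+\int g\,\xi_k^2\Big)\le\lambda\sum_{j=0}^N\Phi_jH(q_j). \tag{12}$$

Choose $A_j\in H^1(\Omega)$ vanishing outside $B_1$, with trace $a$ on $\Gamma_j$ and trace $0$ on the other components. In (7), take
$$\varphi=gu_k-\lambda_k\sum_{j=1}^NG(q_j)A_j$$
and divide by $J_k^2$. The right side is $G(0)T_k/J_k^2\le o(1)$. We compute the left side in three parts.

First, $\operatorname{curl}(gu_k)=g\omega_k-\nabla g\cdot u_k^\perp$. Since $\nabla g$ has compact support, $\int\nabla g\cdot\nabla^\perp\omega_k=0$. So (3) gives
$$J_k^{-2}\ell(gu_k)=\int g\,\xi_k^2+I_k-\lambda_kJ_k^{-2}\int f\cdot(\nabla g+gu_k).$$
The last term is $o(1)(1+I_k)$, because $\|\nabla g\|_2^2\le I_k\max G'$.

Second, let $K(s)=sG(s)-H(s)$. Then $Q_k\nabla g=\nabla[K]_k$, and the divergence theorem gives
$$-\int Q_k\operatorname{div}(gu_k)=-\int u_k\cdot\nabla[K]_k=\lambda_k\sum_{j=0}^N\Phi_jK(q_j).$$

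Third, by Step 1 and (10),
$$J_k^{-2}\ell(A_j)-\int Q_k\operatorname{div}A_j\ \longrightarrow\ -\int_{\Omega_1}\operatorname{div}(QA_j)=q_j\Phi_j .$$

When the three parts are combined, the terms $\Phi_jq_jG(q_j)$ cancel. This proves (12). The choice $G\equiv1$, $H(s)=s$ gives
$$1\le\lambda\sum_{j=1}^N\Phi_jq_j. \tag{13}$$

**Step 4: a logarithmic cutoff.** Let $m=\max_{0\le j\le N}q_j\ge0$. Fix $t<m$ so close to $m$ that no $q_j$ lies in $[t,m)$, and let $\delta>0$. Since $\int_t^m ds/(m-s)=\infty$, there is a smooth nondecreasing $\zeta$ with
$$\zeta'\in C_c^\infty((t,m)),\qquad\zeta(t)=0,\qquad\zeta(m)=1,\qquad\int_t^m\zeta'(s)^2(m-s)\,ds<\delta .$$
Take $G(s)=\int_{-\infty}^s(\zeta')^2$ and $H(s)=\int_{-\infty}^sG$. Then $H(q_j)=0$ if $q_j<m$, and $0\le H(m)<\delta$.

Put $z_k=[\zeta]_k$. By (12), $\|\nabla z_k\|_2^2=I_k\le C\delta$ for large $k$, with $C$ independent of $\delta$. Let $c_k$ be the mean of $z_k$ over $\Omega_3$. Poincaré's inequality gives $\|z_k-c_k\|_{H^1(\Omega_3)}\le C\sqrt\delta$. Apply the trace theorem on each $\Gamma_j$, and use Fubini's theorem to choose a good radius $\rho_k\in(2,3)$. We obtain
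$$|\zeta(q_j)-c_k|\le C\sqrt\delta\quad(1\le j\le N),\qquad \sup_{S_{\rho_k}}|\zeta(Q_k)-c_k|\le C\sqrt\delta .$$
Fix $\delta$ with $C\sqrt\delta<1/4$. The numbers $\zeta(q_j)$, $1\le j\le N$, belong to $\{0,1\}$, so they are all equal.

If they equal $0$, then $m=q_0=0$ and $\zeta(Q_k)<1/2$ on $S_{\rho_k}$. So $Q_k\le-c$ there, for some $c>0$ independent of $k$. This gives (i).

If they equal $1$, then $q_j=m$ for all $j\ge1$, and (13) gives $\lambda\Phi m\ge1$. Also $\zeta(Q_k)>1/2$ on $S_{\rho_k}$, so $Q_k>t$ there. Which case occurs depends only on the $q_j$, and $t$ may be arbitrarily close to $m$. This gives (ii). ∎

## 5. Proof of Theorem A

**Proposition 8.** *There is $J_*=J_*(\Omega,a,f)$ such that every solution of every problem $(R,\lambda,0)$ has $J\le J_*$.*

*Proof.* Otherwise there are such solutions with $J_k\to\infty$. They have $T_k=0$, so Proposition 7 applies.

In case (i), Sard's theorem provides a negative separating level. This contradicts Lemma 5, since $\mu_k=0$.

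In case (ii), fix $t\in(0,m)$ and choose separating levels $t_k$ with $t_k/J_k^2\to t$. Divide the inequality of Lemma 6 by $J_k^2$ and let $k\to\infty$. This gives
$$t\le C(1-\lambda\Phi t)^{1/4}\le C(1-t/m)^{1/4}.$$
Letting $t\uparrow m$ gives $m\le0$, a contradiction. ∎

**Proposition 9.** *Let $R\ge4$. Problem $(R,1,0)$ has a solution. For every $L>J_*$, there is $\mu\geq 0$ such that problem $(R,1,\mu)$ has a solution with $J=L$.*

*Proof.* For $u=\lambda A+\mu Z+w$, represent the functional $\ell$ on $W_R$ by the element $w-\mathcal F_{\lambda,\mu}(w)$. The map $u\mapsto\omega u^\perp$ is continuous and bounded on bounded sets from $H^1$ to $L^{4/3}$, and $L^{4/3}$ maps compactly into $W_R^*$. So $\mathcal F$ is continuous and compact, jointly in $(\lambda,\mu,w)$.

Consider the Leray–Schauder degree of $I-\mathcal F_{\lambda,\mu}$ on the bounded open set
$$\mathcal O_{\lambda,\mu}=\{w\in W_R:\|\operatorname{curl}(\lambda A+\mu Z+w)\|_2<L\}.$$
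Since $\mathcal F_{0,0}(w)$ is orthogonal to $w$, the degree at $(0,0)$ is $1$. By Proposition 8 and homotopy invariance for varying domains, the degree at $(1,0)$ is also $1$. This proves the first assertion.

By (5), $2\pi|\mu|\le C+\sqrt\pi RL$ whenever $\mathcal O_{1,\mu}\neq\emptyset$. So $\mathcal O_{1,\mu}$ is empty for large $\mu$, and the degree there is $0$. Hence there is a solution with $J=L$ for some intermediate $\mu$. ∎

*Proof of Theorem A.* Take solutions of problems $(R,1,0)$ with $R\to\infty$. By Proposition 8 and Lemma 2(a), their Dirichlet integrals are bounded, and $(u_R,P_R)$ is bounded in $H^1(\Omega_r)\times L^2(\Omega_r)$ for each $r$. A subsequence converges weakly in all these spaces, and the velocities converge strongly in $L^4(\Omega_r)$. We may therefore pass to the limit in (3). The limit, with $p=P-|u|^2/2$, is a D-solution.

Suppose the data are invariant under a nontrivial finite group of rotations, centred at the origin. Average $A$ over the group. Then $\mathcal F_{\lambda,0}$ preserves the subspace of invariant fields, and the degree argument in that subspace gives an invariant D-solution. By the main theorem of [12], every D-solution of the unforced equations near infinity converges uniformly to a constant vector. That vector is invariant under the rotations, so it is zero. ∎

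## 6. Proof of Theorem B

Now $\kappa:=-(\nu+2)>0$. Since $\Phi<0$, case (ii) of Proposition 7 cannot occur. Arguing by contradiction, we find $L_0\ge J_*$ with this property: every solution with $J>L_0$ and $T\le1$ satisfies $P<-1$ on some circle $S_\rho$, $2<\rho<3$.

Fix $L>L_0$. From now on, constants may depend on $L$. For each $R$, Proposition 9 gives a solution $u_R$ of some problem $(R,1,\mu_R)$ with $J=L$.

**Step 1: bounds uniform in $R$.** By Lemma 3,
$$T_R=\frac{2\pi}{R^2}\big(M_R\mu_R-\kappa\mu_R^2\big)\le\frac{\pi M_R^2}{2\kappa R^2},\qquad|M_R|\le C. \tag{14}$$
So $T_R\le1$ for large $R$. By the choice of $L_0$ and Sard's theorem, there is a separating level $t\in(-1,-1/2)$. Lemma 5 gives $T_R\ge0$. Then (14) forces
$$|\mu_R|\le|M_R|/\kappa\le C,\qquad T_R\to0 .$$
The other two bounds of Lemma 5 now give $\|\omega_R\|_1\le C$. By Lemma 2(b) and (c),
$$\|u_R\|_4+\|\nabla P_R\|_{L^{4/3}(2<|x|<R)}+\|P_R\|_{L^4(2<|x|<R)}\le C. \tag{15}$$
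As in Section 5, a subsequence converges to a D-solution $u$. It satisfies
$$\omega\in L^1(\Omega),\qquad u\in L^4(\Omega),\qquad P\in L^4(\{|x|>2\}).$$

**Step 2: the limit has $\|\omega\|_{L^2(\Omega)}=L$.** Fix $r\ge2$ and put $\chi_r(x)=\chi(x/r)$. Subtract equations (1) for $u_R$ and $u$, and test with $(1-\chi_r)(u_R-u)$. Apart from $\int(1-\chi_r)|\nabla(u_R-u)|^2$, every term pairs $u_R-u$ with a sequence bounded in $L^{4/3}(\Omega_{2r})$. Since $u_R\to u$ in $L^4(\Omega_{2r})$, these terms tend to zero. Hence
$$\int(1-\chi_r)\omega_R^2\to\int_\Omega(1-\chi_r)\omega^2 .$$
For the remaining part, (4) gives
$$\int\chi_r\omega_R^2=T_R-\int\nabla\chi_r\cdot(\nabla P_R-P_Ru_R).$$
Here $\|\nabla\chi_r\|_4\le Cr^{-1/2}$ and $\|\nabla\chi_r\|_2\le C$, and $P_Ru_R\to Pu$ in distributions. Using (15), we get
$$\limsup_{R\to\infty}\int\chi_r\omega_R^2\le Cr^{-1/2}+C\|Pu\|_{L^2(|x|>r)} .$$
The right side tends to zero as $r\to\infty$. Thus $\|\omega\|_{L^2(\Omega)}=L$. In particular, different values of $L$ give different solutions.

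**Step 3: behaviour at infinity.** Extend $y=u-A$ by zero to $\mathbb R^2$. It is divergence-free and belongs to $L^4$. Its curl $\tilde\omega$ belongs to $L^1\cap L^2$ and equals $\omega$ for $|x|>1$. A harmonic field in $L^4(\mathbb R^2)$ vanishes, so
$$y(x)=\frac1{2\pi}\int_{\mathbb R^2}\frac{(x-z)^\perp}{|x-z|^2}\,\tilde\omega(z)\,dz. \tag{16}$$

We show that $|x|^2\omega(x)\to0$. For $|x|>4$, let $D_x=B_{|x|/2}(x)$ and $d(z)=\operatorname{dist}(z,\partial D_x)$. Let $\Lambda(x)$ be the maximum of $d^2|\omega|$ on $\overline{D_x}$. If $\Lambda(x)>0$, let $z_0$ be a maximum point, and set
$$b=|\omega(z_0)|,\qquad \varrho=\min\{d(z_0)/4,\ b^{-1/2}\}.$$
On $B_{2\varrho}(z_0)$ we have $d\ge d(z_0)/2$, so $|\omega|\le4b$ there. By (16), on $B_\varrho(z_0)$,
$$|u|\le|A|+4b\varrho+\frac{\|\tilde\omega\|_{L^1}}{2\pi\varrho}\le\frac C\varrho .$$
The local maximum principle [4, Theorem 9.20], applied to $\Delta\omega=u\cdot\nabla\omega$, therefore gives $b\le C\varrho^{-2}\int_{B_\varrho(z_0)}|\omega|$. Consequently
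$$\min\{\Lambda(x)/16,\,1\}=b\varrho^2\le C\int_{D_x}|\omega|\longrightarrow0\qquad(|x|\to\infty).$$
So $|x|^2|\omega(x)|\le4\Lambda(x)\to0$.

Finally, put $\mu_\infty=\frac1{2\pi}\int_{\mathbb R^2}\tilde\omega$ and split (16) into three regions.

- The region $|z|<|x|/2$ contributes $\mu_\infty x^\perp/|x|^2+o(1/|x|)$, by dominated convergence.
- The disk $D_x$ contributes at most $C|x|\sup_{D_x}|\omega|=o(1/|x|)$.
- The rest contributes at most $C|x|^{-1}\int_{|z|\ge|x|/2}|\omega|=o(1/|x|)$.

Since $u=\nu x/|x|^2+y$ for $|x|>1$, this proves (2). ∎
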